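# Nearly spanning loose trees in linear hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Im, Kim, Lee and Methuku proved that every $n$-vertex Steiner triple system contains all loose trees on $n-o(n)$ vertices. For trees of maximum degree up to a small power of $n$, we reduce the error term to an absolute constant and require only a minimum degree condition on the host. We show that every large $n$-vertex linear $3$-graph with minimum degree at least $(1/3+\gamma)n$ contains every loose forest on at most $n-3$ vertices with maximum degree at most $n^{c}$, where $c=c(\gamma)>0$. Neither $1/3$ nor $3$ can be improved. Montgomery's solution of Brouwer's conjecture for large Steiner triple systems is a special case. We also show, for every $k$, that the minimum degree threshold for almost spanning loose trees in linear $k$-graphs is $n/k$. This answers a question of Chen and Lo.

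## 1 Introduction

Komlós, Sárközy and Szemerédi [12] proved that minimum degree $(1/2+\gamma)n$ forces every spanning tree of bounded degree in a large $n$-vertex graph. Among $k$-uniform hypergraphs ($k$-graphs), the simplest analogue of a tree is a *loose tree*. It is built from a single vertex by repeatedly adding an edge with exactly one old vertex. A *loose forest* is a vertex-disjoint union of loose trees. Degree conditions forcing spanning loose trees were found by Pavez-Signé, Sanhueza-Matamala and Stein [17], Pehova and Petrova [18], and Chen and Lo [5]. The hosts in these results have $\Theta(n^k)$ edges.

This paper is about *linear* hosts, in which two vertices lie in at most one common edge. The densest linear $3$-graphs are the *Steiner triple systems*, where every pair lies in exactly one edge. Here even matchings are difficult. Brouwer [3] conjectured in 1981 that some matching misses at most four vertices. Keevash, Pokrovskiy, Sudakov and Yepremyan [11] obtained the bound $O(\log n/\log\log n)$, and Montgomery proved the conjecture for large $n$.

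**Theorem 1.1** (Montgomery [16]). *Every large Steiner triple system on $n$ vertices has a matching covering at least $n-4$ vertices.*

For trees, the following was conjectured by Elliott and Rödl [7].

**Theorem 1.2** (Im, Kim, Lee and Methuku [8]). *For every $\varepsilon>0$, every large Steiner triple system on $n$ vertices contains every loose tree on at most $(1-\varepsilon)n$ vertices.*

The authors of [8] asked for the largest $t$ such that every Steiner triple system on $n$ vertices contains all loose trees on $t$ vertices. Im and Lee [9] began the study of minimum degree conditions in linear $k$-graphs. They showed that $\delta_1(G)\ge(1/k+\gamma)n$ forces an almost perfect matching, and every almost spanning loose tree with $o(n)$ leaf edges. Chen and Lo [5, Question 11.4] asked for the threshold that forces *all* almost spanning loose trees of bounded degree.

Our main result determines, for $k=3$, both the threshold and the number of vertices that have to be left over.

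**Theorem 1.3.** *For every $\gamma>0$ there are $c>0$ and $n_0$ such that the following holds. Every linear $3$-graph $G$ on $n\ge n_0$ vertices with $\delta_1(G)\ge(1/3+\gamma)n$ contains every loose forest $T$ on at most $n-3$ vertices with $\Delta_1(T)\le n^c$.*

Taking $T$ to be a matching gives Theorem 1.1, which our proof does not use. Steiner triple systems and $3$-uniform loose trees have odd order, and infinitely many systems of order divisible by $3$ have no perfect matching [4]. So for trees of maximum degree at most $n^c$, the number $t$ above is at least $n-4$ for all large $n$, and at most $n-2$ for infinitely many $n$.

Our second result answers the question of Chen and Lo for every $k$.

**Theorem 1.4.** *For all $k\ge2$ and $\gamma,\varepsilon>0$ there are $c>0$ and $n_0$ such that the following holds. Every linear $k$-graph $G$ on $n\ge n_0$ vertices with $\delta_1(G)\ge(1/k+\gamma)n$ contains every loose tree $T$ on at most $(1-\varepsilon)n$ vertices with $\Delta_1(T)\le n^c$. Moreover, the image of one vertex of $T$ may be prescribed.*

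An example from [9] shows that $1/k$ cannot be lowered in either theorem. For a prime $p\ge k$, take the edges $\{(i,a+ib):i\in[k]\}$ on $[k]\times\mathbb Z_p$, and delete $\gamma p$ vertices with first coordinate $1$. The minimum degree is at least $(1-\gamma)p$, and every matching misses at least $(k-1)\gamma p$ vertices. On the other hand, there are loose trees of maximum degree $2$ with a perfect matching, of every order $k+jk(k-1)$.

The next example shows that $n-3$ cannot be replaced by $n-2$, even if $\delta_1(G)\ge n/2-4$. Take the triples of distinct non-zero vectors of $\mathbb F_2^m$ that sum to zero, and delete the six points of two disjoint triples. The remaining $n=2^m-7$ points sum to zero. Start with one edge and repeatedly attach two edges at a vertex of degree one, until the resulting tree $T$ has $2^{m-1}-5$ edges and hence $n-2$ vertices. All degrees in $T$ are odd. Summing over the edges of a copy of $T$ shows that its vertices sum to zero. The two uncovered points would then be equal, which is impossible.

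Two ideas in our proof come from Montgomery [16]: to absorb pairs from the link of a single vertex, and to use a separate structure that adds up the leftover vertices. The constructions are different. In place of sublinear expanders we use a short entropy argument, which gives gadgets of bounded size. It is related to Janzer's counting of non-degenerate closed walks [10] and to the use of entropy increments in [1]. For a recent exact result on the related problem of rainbow paths, see [2].

**Paper organization.** Section 2 collects notation and tools, and Section 3 outlines the proof. Theorem 1.4 is proved in Section 4. In Section 5 we deduce Theorem 1.3 from an absorption lemma. Sections 6 and 7 construct the gadgets, and Sections 8 and 9 prove the absorption lemma. Section 10 lists open problems.

## 2 Preliminaries

### 2.1 Notation

Constants in a hierarchy $a\ll b$ are chosen from right to left, and $O(\cdot)$ and $\Omega(\cdot)$ may depend on all of them. We ignore rounding where it does not matter. For a function $w$ and a set $S$, we write $w(S)=\sum_{x\in S}w(x)$. The operator norm is $\|\cdot\|$.

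A *$\gamma$-dense* $k$-graph is a linear $k$-graph on $n$ vertices with minimum degree at least $(1/k+\gamma)n$. We always assume that $\gamma\le1/100$ and that $n$ is large. Deleting at most $\gamma n/2$ vertices leaves a $(\gamma/2)$-dense $k$-graph. The set $N(v)$ consists of the other vertices that share an edge with $v$, so $|N(v)|=(k-1)\deg(v)$.

When $k=3$ and $u\in N(v)$, we write $u\circ v$ for the third vertex of the edge through $u$ and $v$. The map $u\mapsto u\circ v$ is an involution of $N(v)$. In a $\gamma$-dense $3$-graph,
$$|V(G)\setminus N(v)|\le(1/3-2\gamma)n\quad\text{for all }v.\tag{2.1}$$
In particular, any three vertices have at least $6\gamma n$ common neighbours.

### 2.2 Structure of loose trees

The *length* of a loose $u$–$v$ path is its number of edges, and its *interior* consists of its vertices other than $u$ and $v$. A path in $T$ is *bare* if its interior meets no other edge of $T$. A *leaf edge* has exactly one vertex of degree greater than one, called its *parent*. A vertex set is *separated* if its members are at pairwise distance at least $5$. The *incidence tree* of $T$ has node set $V(T)\cup E(T)$, with each edge joined to its vertices.

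We need a version of a standard dichotomy (see [13]).

**Lemma 2.1.** *Let $1/n\ll\xi\ll\beta,1/L$. A $3$-uniform loose tree on at least $\beta n$ vertices has $\xi n$ leaf edges, or $\xi n$ bare paths of length $L$ at pairwise distance at least $5$.*

*Proof.* Delete the vertices of degree one from the incidence tree. The resulting tree has at least $\beta n/3$ edges, and its leaves are the leaf edges. If it has fewer than $\xi n$ leaves, it is the union of fewer than $2\xi n$ paths whose inner nodes have degree two. It then contains $\xi n$ disjoint runs of $2L+15$ nodes of degree two. These give disjoint bare paths of length $L+6$. Remove three edges from both ends of each. ∎

### 2.3 Greedy embedding

**Lemma 2.2.** *Let $G$ be $\gamma$-dense, $u\ne v$ and $|F|\le\gamma n/2$. For at least $\gamma n/2$ vertices $x$, the edges through $ux$ and $xv$ form a loose $u$–$v$ path whose interior avoids $F$.*

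*Proof.* There are at least $2(k-1)\gamma n$ common neighbours $x$. Each vertex of $F\setminus\{u,v\}$ rules out at most $2(k-1)$ of them, and an edge containing both $u$ and $v$ rules out at most $k$. For any other $x$, the two edges meet only in $x$. ∎

**Lemma 2.3.** *Let $G$ be $\gamma$-dense, $T$ a loose forest and $Z\subseteq V(T)$ separated. Let $\phi:Z\to V(G)$ be injective, and let $F\subseteq V(G)\setminus\phi(Z)$ satisfy $|V(T)|+|F|\le\gamma n/2$. Then $\phi$ extends to an embedding of $T$ that avoids $F$.*

*Proof.* Root each component, at a vertex of $Z$ if possible. For every other $z\in Z$, call the last two edges on the path from the root to $z$ a *connector*. Connectors are vertex-disjoint. Embed $T$ from the roots downwards, avoiding $F$, $\phi(Z)$ and the vertices already used. Embed each connector in one step by Lemma 2.2. Any other edge can be embedded because a forbidden vertex blocks at most one edge at a given vertex. ∎

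### 2.4 Tools

Besides the inequalities of Chernoff, Azuma and McDiarmid, we use three results.

**Theorem 2.4** (Tropp [19]). *Let $X_1,\dots,X_m$ be a martingale difference sequence of real symmetric $d\times d$ matrices with $\|X_i\|\le a$. Then $\mathbb P(\|\sum X_i\|\ge s)\le2d\exp(-s^2/(8ma^2))$.*

**Lemma 2.5** (Montgomery [15]). *For large $m$ there is a bipartite graph of maximum degree at most $40$, with classes $I$ and $O_0\cup O_1$, where $|I|=3m$ and $|O_0|=|O_1|=2m$, with the following property. For every $m$-subset $O'\subseteq O_1$, there is a perfect matching between $I$ and $O_0\cup O'$.*

A hypergraph is *bipartite* with parts $A$ and $B$ if every edge has exactly one vertex in $A$. The next theorem is the case without forbidden submatchings of the main result of [6].

**Theorem 2.6** (Delcourt and Postle [6]). *For all $r\ge2$ and $\beta\in(0,1)$ there is $\alpha_0>0$ such that the following holds for large $D$. Let $H$ be a bipartite multi-hypergraph with edges of size at most $r$ and codegrees at most $D^{1-\beta}$. If all degrees in $A$ are at least $(1+D^{-\alpha_0})D$ and all degrees in $B$ are at most $D$, then some matching covers $A$.*

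Given non-negative edge weights, the *load* of a vertex or pair is the total weight of the edges containing it.

**Corollary 2.7.** *For every $r$ there is $\alpha=\alpha(r)\in(0,1/10]$ such that the following holds for large $n$. Let $H$ be a weighted bipartite hypergraph on at most $2n$ vertices with edges of size at most $r$. Suppose that loads are at least $1+n^{-\alpha}$ in $A$, at most $1$ in $B$, and at most $n^{-1/4}$ on pairs. Then some matching covers $A$.*

*Proof.* Put $D=n^{2r}$ and replace an edge of weight $x$ by $\lfloor Dx\rfloor$ copies. Rounding costs $O(n^r)$ in each degree. Apply Theorem 2.6 with $\beta=1/(8r)$, taking $\alpha<2r\alpha_0$. ∎

## 3 Proof sketch of Theorem 1.3

As in [5], we split the tree into a small subtree $T_1$ and a remainder $T_2$ that share one vertex.

**Step 1: prepare $T_1$.** Find a set $A$, smaller than $T_1$ by a linear number of vertices, such that $T_1$ embeds into $A\cup U$ for every set $U$ of a specified size.

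**Step 2: embed $T_2$.** Apply Theorem 1.4 outside $A$.

**Step 3: absorb.** Take $U$ from the unused vertices.

The difficulty lies in Step 1. In the second example of Section 1, the sum of the vertices used by the tree is forced. Thus no gadget can trade one vertex for another. We can still hope to trade $\{u,v\}$ for $\{u',v'\}$ when $u\circ v=u'\circ v'$. In Section 6 we prove that almost all such trades are possible in every $\gamma$-dense $3$-graph, using gadgets called *ladders*. In Section 7 we assemble ladders into *selectors*, which cover any one member of a given list of pairs or vertices.

If $T_1$ has many bare paths, there are selectors for single vertices, and Step 1 follows by distributive absorption. If $T_1$ has many leaf edges, we only have selectors for pairs in the link of one vertex. We use these to build a device that replaces any four uncovered vertices by three. It can be used only $n^{1-\Omega(1)}$ times, so a fractional matching argument first reduces the leftover to that size.

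## 4 Embedding almost spanning trees

In this section $k\ge2$ is arbitrary, and $K$ denotes a sufficiently large constant depending only on $\gamma$ and $k$.

### 4.1 A fractional matching

Im and Lee [9] showed that a $\gamma$-dense $k$-graph has a perfect fractional matching. We need one whose weights are all comparable.

**Lemma 4.1.** *Every $\gamma$-dense $k$-graph has a weighting $\mu:E(G)\to[\gamma/n,1/(\gamma n)]$ in which every vertex has load $1$. Let $\Pi(u,v)=\mu(e)/(k-1)$ if $u\neq v$ lie in an edge $e$, and let $\Pi(u,v)=0$ otherwise. Then $\Pi$ is doubly stochastic, and for every $\eta>0$ there is $L=L(\eta,\gamma,k)$ such that all entries of $\Pi^L$ are at most $(1+\eta)/n$.*

*Proof.* Let $\overline N(v)=V(G)\setminus N(v)$. Then $|\overline N(v)|\le\deg(v)-k\gamma n$. So the map sending a function $s$ to $v\mapsto(1+s(\overline N(v)))/\deg(v)$ is a contraction of $[0,1/(k\gamma n)]^{V(G)}$. Its fixed point satisfies $s\ge1/n$ and
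$$\sum_{e\ni v}s(e)=\deg(v)s(v)+s(N(v))=1+s(V(G))\quad\text{for every }v.$$
Take $\mu(e)=s(e)/(1+s(V(G)))$.

Counting common neighbours shows that all entries of $\Pi^2$ are at least $\lambda/n$, where $\lambda=\gamma^3/k$. Thus $\Pi^2$ is a mixture, with weights $\lambda$ and $1-\lambda$, of the uniform matrix and a doubly stochastic matrix. Hence the entries of $\Pi^{2j+1}$ are at most $1/n+(1-\lambda)^j/(\gamma n)$. ∎

A *$\mu$-step* from $v$ chooses an edge $e\ni v$ with probability $\mu(e)$ and orders $e\setminus\{v\}$ uniformly at random. Each new vertex has law $\Pi(v,\cdot)$.

### 4.2 Spreading a small tree evenly

**Lemma 4.2.** *Let $1/n\ll c\ll\beta\ll\eta,\theta,\gamma,1/k$, with $\theta\le1/2$. In the setting of Lemma 2.3, suppose that $T$ is a tree with $\Delta_1(T)\le n^c$, that $1\le|Z|\le n^{1-\theta}$, and that $|V(T)|+|F|\le\beta n$. There is a random extension $\phi$ such that, for every $w:V(T)\setminus Z\to[0,n^c]$, some random function $\bar w:V(G)\to[0,\infty)$ has the following properties.*

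1. *With probability $1-o(1)$, we have $\bar w(u)\le(1+\eta)\sum_xw(x)/n+n^{-\theta/2}$ for all $u$.*
2. *For any fixed symmetric matrices $A_u$ of a common order at most $n$ and of norm at most $1$, with probability $1-o(1)$ we have*
$$\Big\|\sum_xw(x)A_{\phi(x)}-\sum_u\bar w(u)A_u\Big\|\le n^{0.6}.$$

*Proof.* Follow the proof of Lemma 2.3. Embed each connector uniformly at random among the available paths. Embed every other edge by a $\mu$-step conditioned on avoiding the forbidden vertices. This condition has probability at least $1-\beta/\gamma$.

Let $p_x(u)$ be the probability that $\phi(x)=u$, given the earlier steps, so that $p_x(u)\le K/n$. Put $\bar w(u)=\sum_xw(x)p_x(u)$. Then (2) follows from Theorem 2.4.

Choose $L$ by Lemma 4.1 for $\eta/2$; we may assume that $\beta\ll1/L$. The vertices within distance $L+2$ of $Z$ contribute at most $Kn^{c-\theta}(kn^c)^{L+3}\le n^{-\theta/2}/2$ to $\bar w(u)$. Let $D$ be the set of the other vertices. For $x\in D$, let $x^{(j)}$ be the vertex at distance $j$ from $x$ on the path to the root. Put
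$$S_j(u)=\sum_{x\in D}w(x)\,\Pi^j(\phi(x^{(j)}),u)\qquad(1\le j\le L).$$
The set $D$ contributes at most $S_1(u)/(1-\beta/\gamma)$ to $\bar w(u)$.

For $j<L$, each step of the embedding contributes at most $n^{-0.9}$ to $S_j(u)$. The conditional expectations of these contributions sum to at most $S_{j+1}(u)/(1-\beta/\gamma)$. By Azuma's inequality, with probability $1-o(1)$,
$$S_j(u)\le S_{j+1}(u)/(1-\beta/\gamma)+n^{-1/3}\quad\text{for all }j<L\text{ and all }u.$$
Since $S_L(u)\le(1+\eta/2)\sum_xw(x)/n$, statement (1) follows. ∎

### 4.3 Proof of Theorem 1.4

Let $1/n\ll c\ll1/M\ll\beta\ll1/L\ll\varepsilon,\gamma,1/k$ and $\eta=\varepsilon/10$. Let $r$ be the vertex whose image is prescribed.

**Step 1: cut $T$ into pieces.** Root the incidence tree $I$ at $r$, and repeatedly cut off a lowest node with at least $M$ descendants. This gives a set $C\ni r$ of at most $2n/M+1$ nodes such that every component of $I-C$ has at most $M$ nodes.

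Add to $C$ the branching nodes of the smallest subtree of $I$ containing $C$. Every component now has at most two neighbours in $C$. This remains true when we add all vertices of the edges in $C$. Fewer than $|C|$ components have two neighbours. Whenever these two are at distance less than $L$ in $T$, add the edges of the path between them, with all their vertices. The final set $C$ forms a loose forest $T_0$ on at most $\beta n/k$ vertices.

The edges in a component of $I-C$ form a *piece*, and its vertices in $T_0$ are its *pins*. A piece has one pin, or two pins at distance at least $L$. In the second case, the path between the pins has at least $L/3$ edge-disjoint subpaths of length two avoiding the pins. Choose one, the *splice*, whose interior vertices and everything hanging from them make up at most a $3/L$ proportion of the unpinned vertices of the piece. Call these vertices *irregular*. There are at most $3n/L$ irregular vertices in total.

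Every other vertex outside $T_0$ is joined to a unique pin of its piece by a path that uses no splice edge. Let $w_j(a)$ be the number of such vertices at distance $j$ from the pin $a$. Then $w_j(a)\le n^{2c}$, and $w_j=0$ for $j>M$.

**Step 2: embed $T_0$.** Join the components of $T_0$ in a row by auxiliary edges, each with $k-2$ new vertices. Apply Lemma 4.2 to this tree with $Z=\{r\}$ and $2c$ in place of $c$, and then discard the auxiliary vertices. Use the weightings $w_j$ and the diagonal matrices $A_v=\operatorname{diag}(\gamma n\Pi(v,u))_u$. The root contributes $o(1)$ below, so we obtain an embedding $\phi$ of $T_0$ with
$$\sum_aw_j(a)\Pi(\phi(a),u)\le(1+\eta)\sum_aw_j(a)/n+o(1)\quad\text{for all }j,u.\tag{4.1}$$
Let $G'=G\setminus\phi(V(T_0))$. It is $(\gamma/2)$-dense; let $\mu'$ and $\Pi'$ be given by Lemma 4.1.

**Step 3: embed the pieces.** We map each piece at random, working outwards from its pins.

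- An edge at a pin is mapped by a $\mu$-step conditioned on landing in $G'$.
- The splice is mapped to a uniformly random path of length two in $G'$ between the images of its ends. We abort if these images coincide.
- Every other edge is mapped by a $\mu'$-step.

Given the earlier steps, each new vertex takes any particular value with probability at most $K/n$. So the map is injective with probability $1-O(1/n)$.

Form a bipartite hypergraph whose parts are the set of pieces and $V(G')$. Each injective outcome gives an edge, consisting of the piece and the images of its unpinned vertices, and weighted by its probability. Every piece has load $1-O(1/n)$. As $\Pi'$ is doubly stochastic, (4.1) shows that every vertex of $G'$ has load at most
$$(1+\eta)^2(1-\varepsilon)+3K/L+o(1)\le1-\varepsilon/2.$$

A piece and a vertex have load $O(1/n)$. Now fix distinct $u,u'\in V(G')$ and two unpinned vertices of one piece. We bound the probability that they are mapped to $u$ and $u'$.

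- If they are placed in different steps, it is $O(n^{-2})$.
- If they are placed in one $\mu'$-step, that step must start on the edge through $uu'$, so it is $O(n^{-2})$.
- If both are interior to the splice, there are $O(n)$ possibilities for the images of its ends and middle vertex. Each has probability $O(n^{-3})$.
- If they lie in an edge at a pin, it is $O(1/n)$, and it is zero unless the pin is mapped into the edge through $uu'$. This holds for at most $kn^c$ pieces.

So all pairs have load $O(n^{c-1})$. Divide the weights by $1-\varepsilon/2$ and apply Corollary 2.7. The resulting matching extends $\phi$ to $T$. ∎

## 5 From absorption to embedding: proof of Theorem 1.3

From now on $k=3$. The following lemma is proved in Sections 8 and 9.

**Lemma 5.1** (Absorption lemma). *Let $1/n\ll c\ll\varepsilon\ll\beta\ll\gamma$, and let $G$ be $\gamma$-dense. Let $T_1$ be a loose tree on $n_1\in[\beta n,4\beta n]$ vertices with $\Delta_1(T_1)\le n^c$, and let $r\in V(T_1)$. Then there are a set $A\subseteq V(G)$, a vertex $v_0\in A$ and an integer $m_0\ge\varepsilon n$, with $|A|+m_0\le n_1+3$, such that the following holds. For every set $U$ of $m_0$ vertices outside $A$, there is an embedding of $T_1$ into $G[A\cup U]$ that maps $r$ to $v_0$.*

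*Proof of Theorem 1.3.* Let $1/n\ll c\ll\varepsilon\ll\beta\ll\gamma$. By adding isolated vertices, we may assume that $T$ has exactly $n-3$ vertices. If $T$ has an even number of components, add one more isolated vertex $x^*$. Let the components be $C_1,\dots,C_{2j+1}$. For each $i\le j$, add an edge meeting $C_{2i-1}$, $C_{2i}$ and $C_{2i+1}$. This gives a tree $T^+$ of maximum degree at most $n^c+2$. Root it at $x^*$ if this vertex exists, and arbitrarily otherwise.

Let $r$ be a lowest vertex whose subtree has at least $\beta n$ vertices. By taking some of the branches below $r$, we obtain a subtree $T_1\ni r$ on $n_1\in[\beta n,4\beta n]$ vertices. The rest of $T^+$ is a tree $T_2$ with $V(T_1)\cap V(T_2)=\{r\}$. Since $x^*$ has degree at most two, $r\ne x^*$, and so $x^*\notin V(T_1)$.

Apply Lemma 5.1, with $2c$ in place of $c$. The $3$-graph $G'=G\setminus(A\setminus\{v_0\})$ is $(\gamma/2)$-dense and has at least $n-n_1-2+m_0$ vertices. The tree $T_2$ has $n-n_1-2$ vertices other than $x^*$. By Theorem 1.4, it embeds into $G'$ with $r$ mapped to $v_0$. After we discard $x^*$, at least $m_0$ vertices outside $A$ are unused. Choose $U$ among them and embed $T_1$ into $A\cup U$. ∎

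## 6 Ladder lemma

Let $G$ be $\gamma$-dense. Define a graph $\Gamma$ on the ordered pairs of distinct vertices of $G$ as follows. For each $p\in N(x)\cap N(x')$ with $pxx'\notin E(G)$, join $(x,x')$ to $(p\circ x,p\circ x')$, and give this edge the *label* $p$. Then $\Gamma$ is a simple undirected graph, with all degrees between $n/3$ and $n$.

A *ladder* is a walk $(y_0,y_0'),\dots,(y_m,y_m')$ in $\Gamma$ of odd length $m\ge3$, with labels $p_1,\dots,p_m$, such that all the vertices $y_i,y_i',p_i$ are distinct. Its *interior* consists of these vertices other than $y_0,y_0',y_m,y_m'$.

Fix $\kappa\in(0,1/2)$ and $L$. A walk from $s$ to $s'$ in $\Gamma$ is *robust* if, for every $F\subseteq V(G)$ with $|F|\le n^{1-\kappa}$, there is a ladder from $s$ to $s'$ of length at most $L$ whose interior avoids $F$.

**Lemma 6.1** (Ladder lemma). *Let $1/n\ll1/L\ll\eta,\kappa$ and $j\in\{1,3\}$. At most $\eta n^{j+2}$ walks of length $j$ in $\Gamma$ are not robust.*

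We extend a random walk and then resample it given its ends. The entropy of the walk is bounded, so at some scale the ends reveal little about the individual steps.

*Proof.* Let $X_0,X_1,\dots$ be the stationary simple random walk on $\Gamma$. Let $h(i)=H(X_i\mid X_0)$, so $0\le h(i)\le2\log n$. Put $K=\lceil10/(\eta\kappa)\rceil$. By telescoping, some $\ell\in\{4,8,\dots,2^{K+1}\}$ satisfies
$$h(2\ell)-h(\ell)\le(2\log n)/K.\tag{6.1}$$
We may assume that $L\ge4\ell$. Let $X=(X_0,\dots,X_{2\ell})$, and let $X'$ be a conditionally independent copy of $X$ given $(X_0,X_{2\ell})$.

For each non-robust walk of length $j$, fix a set witnessing this. Let $F$ be the witness for $X_0,\dots,X_j$, or the empty set if this walk is robust. Let $W$ consist of $F$ and all vertices of $G$ that occur in $X$, including labels. Then $W$ is determined by $X$, and $|W|\le2n^{1-\kappa}$.

Say that a step *brings* its label and the two coordinates of the pair it reaches. From any pair, at most three steps bring a given vertex, so this happens with probability at most $9/n$. Hence, with probability $1-o(1)$, neither $X$ nor $X'$ repeats a vertex of $G$, and no step of $X$ after the $j$th brings a vertex of $F$.

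Fix $i\le\ell$, and condition on $X$ and $X'_0,\dots,X'_{i-1}$. Let $\lambda$ be the conditional law of $X_i'$. It is the law of a step from $X'_{i-1}$ conditioned on the walk ending at $X_{2\ell}$. Let $\lambda_0$ be the law of an unconditioned step. The set $E$ of steps that bring a vertex of $W$ has $\lambda_0(E)\le18n^{-\kappa}$. By the data processing inequality for relative entropy,
$$\lambda(E)\log(n^\kappa/18)\le D(\lambda\,\|\,\lambda_0)+\log2.$$
By the Markov property, the expectation of $D(\lambda\,\|\,\lambda_0)$ is
$$I(X_i;X_{2\ell}\mid X_{i-1})=h(2\ell-i+1)-h(2\ell-i).$$
These expectations sum over $i\le\ell$ to $h(2\ell)-h(\ell)$.

By reversibility, the same argument applies to the last $\ell$ steps of $X'$, traversed backwards. Together, these $2\ell$ steps bring every vertex of $X'$ outside its two end pairs. By (6.1), the probability that one of these vertices lies in $W$ is at most
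$$\frac{(4\log n)/K+2\ell\log2}{\kappa\log n-\log18}\le\frac\eta2.$$

So with probability at least $1-\eta$, the walk $X_0',\dots,X'_{2\ell},X_{2\ell-1},\dots,X_j$ is a ladder of length $4\ell-j$ whose interior avoids $F$. By the choice of $F$, the walk $X_0,\dots,X_j$ is then robust. Every walk of length $j$ has probability at least $n^{-j-2}$, which proves the lemma. ∎

## 7 Selector lemma

### 7.1 Marked sets

We treat leaf edges and bare paths in parallel.

In the *leaf setting*, a *marked set* is a vertex set in which some vertices are designated as *slots*. It is *tileable* if it has a perfect matching in $G$ with exactly one slot in each edge. Slots will be the images of parents of leaf edges.

In the *path setting*, a marked set is a vertex set with a family of *sockets* $(b,b',\ell)$, where the vertices $b,b'$ of the sockets are distinct members of the set. It is *tileable* if it can be partitioned into loose paths, one $b$–$b'$ path of length $\ell$ for each socket.

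In both settings, a disjoint union of tileable sets is tileable.

**Proposition 7.1.** *Consider a ladder of length $m\le L$, and a set $F$ of $o(n)$ vertices avoiding its interior. In either setting there is a marked set $B$ of size $O(L)$, disjoint from $F\cup\{y_0,y_m,y_0',y_m'\}$, such that $B\cup\{y_0,y_m\}$ and $B\cup\{y_0',y_m'\}$ are both tileable.*

*Proof.* Put $f_i=y_{i-1}p_iy_i$ and $f_i'=y_{i-1}'p_iy_i'$. The edges $f_1,f_2',f_3,\dots,f_m$ form a perfect matching of the interior together with $\{y_0,y_m\}$. In the leaf setting, let $B$ be the interior, with the labels as slots.

In the path setting, use Lemma 2.2 to join $y_i$ to $y_i'$ by a path of length two for each $1\le i<m$, using new vertices outside $F$. Add these vertices to $B$. The new paths and $f_1,f_2',f_3,\dots,f_m$ form one loose $p_1$–$p_m$ path, so we take the socket $(p_1,p_m,3m-2)$. (This way of threading a path through an absorber is standard; see [14].)

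The statement for $\{y_0',y_m'\}$ follows by symmetry. ∎

### 7.2 Selectors

Given a vertex $z$ and a set $\Lambda\subseteq N(z)$, we consider three kinds of *terminals*.

- A *mixed pair* is a pair $(u,u\circ z)$ with $u\in\Lambda$, in which only $u$ is a slot.
- A *plain pair* is such a pair with no slot.
- In the path setting, a terminal is any single vertex.

A *selector* for disjoint terminals $e_1,\dots,e_d$ of one kind is a marked set $B$, disjoint from all of them, such that each $B\cup e_i$ is tileable.

**Lemma 7.2** (Selector lemma). *Let $1/n\ll1/L\ll\gamma,\kappa$, and let $G$ be $\gamma$-dense. There are $z$ and $\Lambda\subseteq N(z)$ with $|\Lambda|\ge(2/3+\gamma)n$ such that the following holds. For any $F$ with $|F|\le n^{1-2\kappa}$, any family of at most $40$ disjoint terminals of one kind has a selector of size at most $L$ that avoids $F$.*

*Proof.* Apply Lemma 6.1 with $\eta=\gamma^4$ and a length bound $L_0$, where $1/L\ll1/L_0$. Call a directed edge of $\Gamma$ *bad* if it is the middle edge of more than $\gamma^2n^2$ non-robust walks of length three. There are at most $\gamma^2n^3$ bad edges, so some $z$ is the label of at most $\gamma^2n^2$ of them. Let $\Lambda$ consist of those $u\in N(z)$ for which at most $\gamma n$ bad edges with label $z$ start at a pair $(u,\cdot)$. Then $|\Lambda|\ge|N(z)|-\gamma n$.

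**Claim 7.3.** *Let $e_1,e_2$ be disjoint terminals of one kind. For all but $3\gamma n$ terminals $e_0$ of that kind, and for every $F'$ with $|F'|\le n^{1-\kappa}/2$, there is a selector for $e_0,e_1,e_2$ of size $O(L_0)$ that avoids $F'$.*

*Proof of claim.* We may assume that $e_0$ is disjoint from $e_1$ and $e_2$. We look for eight new vertices $p,p',x_j,x_j'$, where $j\in\{0,1,2\}$, such that

- **(S1)** $e_j\cup\{p,p',x_j,x_j'\}$ is tileable for each $j$;
- **(S2)** for $i=1,2$, there is a robust walk from $(x_i,x_0)$ to $(x_i',x_0')$.

Suppose first that the terminals are pairs $e_j=(u_j,v_j)$. Choose a common neighbour $p$ of the $u_j$ and a common neighbour $p'$ of the $v_j$. Put $x_j=p\circ u_j$ and $x_j'=p'\circ v_j$. Make $p'$ a slot, and make $p$ a slot if the pairs are plain. The edges $pu_jx_j$ and $p'v_jx_j'$ give (S1). For all but $2\gamma n$ choices of $u_0$, neither of the edges from $(u_i,u_0)$ to $(v_i,v_0)$ is bad. Then, for all but $2\gamma^2n^2$ choices of $(p,p')$, neither of the sequences
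$$(x_i,x_0),\ (u_i,u_0),\ (v_i,v_0),\ (x_i',x_0')$$
is a non-robust walk.

Suppose next that the terminals are vertices $u_j$. Choose a common neighbour $p$ of the $u_j$ and put $x_j=p\circ u_j$. Then choose a common neighbour $p'$ of the $x_j$ and put $x_j'=p'\circ x_j$. With the socket $(p,p',2)$, the edges $pu_jx_j$ and $x_jx_j'p'$ give (S1). For fixed $u_i$, the edge from $(x_i,x_0)$ to $(x_i',x_0')$ determines $(u_0,p,p')$. So by Lemma 6.1 with $j=1$, all but $\gamma n$ vertices $u_0$ have at most $2\gamma^2n^2$ choices of $(p,p')$ that give a non-robust edge.

In both cases there are at least $36\gamma^2n^2$ choices of $(p,p')$. For all but $O(n^{2-\kappa})$ of them, the eight vertices are distinct and avoid $F'$ and the terminals. So (S1) and (S2) can be satisfied.

By (S2) and Proposition 7.1, there are disjoint marked sets $B_1,B_2$, avoiding $F'$ and all vertices named so far, such that $B_i$ becomes tileable on adding either $\{x_0,x_0'\}$ or $\{x_i,x_i'\}$. Together, $B_1$ and $B_2$ can cover any two of the three pairs $\{x_j,x_j'\}$. By (S1), their union with the eight vertices is a selector. ∎

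Selectors can be glued. If $B$ and $B'$ are selectors for $\mathcal S\cup\{e_0\}$ and $\mathcal S'\cup\{e_0\}$, and all these sets and terminals are disjoint, then $B\cup B'\cup e_0$ is a selector for $\mathcal S\cup\mathcal S'$.

Given any four disjoint terminals, choose a new terminal $e_0$ that satisfies Claim 7.3 for both $e_1,e_2$ and $e_3,e_4$. Gluing gives a selector for $e_1,\dots,e_4$. Repeatedly gluing selectors for four terminals along new terminals gives selectors for $6,8,\dots,40$ terminals. At each stage we have to avoid only $F$ and $O(1)$ further vertices. Smaller families can be padded with new terminals. ∎

We now apply Montgomery's distributive absorption [15]. Take $L$ large enough for Lemma 7.2 to hold with $\gamma/2$ as well.

**Corollary 7.4.** *Let $\mathcal O$ be a family of $s$ disjoint terminals of one kind, where $s$ is large, and let $q\le s/2$. Let $F$ contain these terminals. Suppose that $|F|+4Ls$ is at most $n^{1-2\kappa}$ in the leaf setting, or at most $\gamma n/2$ in the path setting. Then there is a marked set $B$ of size at most $4Ls$, avoiding $F$, whose union with any $s-q$ members of $\mathcal O$ is tileable.*

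*Proof.* Apply Lemma 2.5 with $m=s-q$, and delete all but $s$ vertices of $O_1$. Identify what remains of $O_1$ with $\mathcal O$, and identify $O_0$ with $2m$ new disjoint terminals. For each $i\in I$ in turn, choose a selector for its neighbourhood, avoiding all vertices used so far. In the path setting, do this by applying Lemma 7.2 after deleting from $G$ all used vertices except these terminals. Let $B$ be the union of the selectors and the terminals in $O_0$. The matchings in Lemma 2.5 give the required tilings. ∎

## 8 Absorption lemma for trees with many bare paths

For the proof of Lemma 5.1, let $\alpha=\alpha(3)$ be as in Corollary 2.7, and put $\theta=\alpha/50$ and $\kappa=\theta/4$. Let $L$ be as in Corollary 7.4, and choose constants with
$$\varepsilon\ll\rho\ll\xi\ll\beta,1/L.$$
By Lemma 2.1, there are two cases. In this section, $T_1$ has $\xi n$ bare paths of length $L$ at pairwise distance at least $5$. We work in the path setting and put $m_0=\lceil\varepsilon n\rceil$.

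For distinct vertices $u,b,b'$, there are $\gamma n/20$ loose $b$–$b'$ paths of length four through $u$ that are otherwise disjoint. Indeed, we can find them one at a time. Choose $x\in N(b)\cap N(u)$ such that $x$, $b\circ x$ and $u\circ x$ are new, and join $u\circ x$ to $b'$ by Lemma 2.2.

Include each vertex in a set $R$ independently with probability $\rho$. By Chernoff's inequality, we can fix $R$ with $\rho n/2\le|R|\le2\rho n$ such that, for all $u,b,b'$, more than $6m_0$ of these paths have their six other vertices in $R$.

Apply Corollary 7.4 to the vertices of $R$, with $q=6m_0$, to obtain $B$. Let $A_0$ consist of $R$, $B$ and $m_0$ further sockets of length four on new vertices. Then $A_0\cup U$ is tileable for every set $U$ of $m_0$ vertices outside $A_0$. To see this, greedily fill each further socket with one vertex of $U$ and six vertices of $R$. The rest of $R$ together with $B$ is tileable.

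The set $A_0$ has fewer than $\xi n-1$ sockets, each of length at most $L$. For each socket, choose a subpath of that length in a different one of our bare paths, avoiding $r$. Delete the edges and interiors of these subpaths from $T_1$. Their ends form a separated set in the remaining forest. By Lemma 2.3, this forest has an embedding that maps the ends to the corresponding socket vertices and otherwise avoids $A_0$.

Let $A$ be the union of its image with $A_0$, and let $v_0$ be the image of $r$. A tiling of $A_0\cup U$ completes the embedding of $T_1$, and $|A|+m_0=n_1$. This proves Lemma 5.1 in the first case. ∎

## 9 Absorption lemma for trees with many leaf edges

We keep the constants of Section 8 and assume that $T_1$ has at least $\xi n$ leaf edges. We work in the leaf setting, with $z$ and $\Lambda$ from Lemma 7.2. Put $t=\lceil2n^{1-\alpha/4}\rceil$.

### 9.1 Reducing the leftover to three vertices

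**Lemma 9.1.** *There is a marked set $A_0$ of size at most $n^{1-\theta/2}$ with the following property. For every unmarked set $W$ of $t+3$ vertices outside $A_0$, the set $A_0\cup W$ becomes tileable after removing three suitable vertices that are not slots.*

We first describe how to replace three uncovered vertices by two. A *merge* with input $(a,g,b)$ is specified by two choices.

1. Choose $p\in\Lambda\cap N(a)$ with $\bar p:=p\circ z\in N(b)$. Put $h=p\circ a$ and $q=\bar p\circ b$.
2. Choose $x\in N(g)\cap N(q)$ with $q':=x\circ g\in N(h)$. Put $a'=q\circ x$ and $b'=q'\circ h$.

By (2.1), there are always at least $\gamma n$ options for each choice. The *objects* of the merge are the mixed pair $(p,\bar p)$ and the ordered edges $(q,x,a')$ and $(q',h,b')$. The first vertex of each is a slot. If all vertices involved are distinct, the three edges
$$pah,\qquad q\bar pb,\qquad q'xg$$
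tile the input and the objects, except for $a'$ and $b'$.

A *reduction* of four distinct vertices $u_1,\dots,u_4$ consists of a plain pair $(y,\bar y)$ followed by three merges, with inputs
$$(u_1,u_2,y),\qquad(u_3,u_4,a_1'),\qquad(\bar y,b_1',a_2').$$
Here subscripts on $a'$ and $b'$ indicate the merge. We always order the four vertices so that $u_1,u_3\ne z$. A reduction is specified by seven choices. It has ten objects, which occupy ten *roles*: one plain pair, three mixed pairs and six edges.

The reduction is *proper* if its objects are disjoint from each other and from $u_1,\dots,u_4$. In that case the four vertices and the objects can be tiled, except for the three vertices $b_2',a_3',b_3'$.

**Claim 9.2.** *Any four vertices have at least $(\gamma n)^7/2$ proper reductions. If the objects in a non-empty set of roles are prescribed, and $d$ of these are edges, then $O(n^{6-d})$ reductions agree with them.*

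*Proof.* Make the seven choices in turn, each uniformly among its options. Every outcome has probability between $n^{-7}$ and $(\gamma n)^{-7}$.

Given the past, each vertex created by a choice is an injective function of that choice. So it equals $z$, one of the $u_i$, or a vertex from an earlier choice with probability $O(1/n)$. In each merge, $b$ is created by the choice immediately before the merge, while $a$ and $g$ are older. Hence:

($*$) Given the history before $b$ is created, $a$ and $g$ are fixed, and $(b,p,x)$ takes any given value with probability at most $(\gamma n)^{-3}$.

Two vertices created by the same choice can coincide only if $z\in\{a,b\}$, $g\in\{q,h\}$, $h=q$ or $a'=b'$. The first two events have probability $O(1/n)$ by the above. For fixed $a,g,p,x$, each of the last two holds for at most one $b$. So by ($*$), they also have probability $O(1/n)$. This proves the first statement.

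For the second, it suffices to show that the prescribed objects occur with probability $O(n^{-d-1})$. Given the history before a merge, its mixed pair determines $p$, and either of its edges determines both $p$ and $x$. So a merge with $d_i$ prescribed edges contributes a factor $O(n^{-d_i})$.

We gain one more factor $1/n$ at the first stage where anything is prescribed. This is clear if that stage is the plain pair, or a merge with $d_i\le1$. If $d_i=2$ then, given $a$, the two edges determine $p=h\circ a$, $b=\bar p\circ q$ and $x$. Now apply ($*$). ∎

**Claim 9.3.** *There is a family of at most $10n^{1-\theta}$ vertex-disjoint objects in which any four vertices have $20t$ proper reductions, no two sharing an object.*

*Proof.* Put $N=n^{1-\theta}$. For each role, sample a list of $N$ independent uniformly random objects of the appropriate kind. There are between $n/2$ and $n$ pairs, and between $n^2/2$ and $n^2$ ordered edges. Call an entry *isolated* if it is disjoint from all other entries. Our family will consist of the isolated entries.

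Fix four vertices. Let $\Xi$ be the largest number of their proper reductions that consist of isolated entries from the correct lists, with no entry shared.

Fix one position in each list. By Claim 9.2, these ten entries form a proper reduction with probability $\Omega(n^{7-16})$. Condition on their values. The probability that one of them is not isolated is $O(N/n)$. Consider the other choices of ten positions that agree with ours in exactly a given set of $s$ roles, where $1\le s\le9$ and $d$ of these roles are edges. The expected number of them that form a reduction is
$$O\big(N^{10-s}\cdot n^{6-d}\cdot n^{-(4-s+d)}\cdot n^{-2(6-d)}\big)=O\big((N/n)^{10-s}\big)=o(1).$$
It follows that $\mathbb E\,\Xi=\Omega(N^{10}n^{-9})=\Omega(n^{1-\alpha/5})$.

An object meets at most three isolated entries, so changing one entry changes $\Xi$ by at most $4$. By McDiarmid's inequality, $\Xi\ge20t$ with probability $1-o(n^{-4})$. A union bound completes the proof. ∎

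*Proof of Lemma 9.1.* Take the family from Claim 9.3. It contains at least $60t$ mixed pairs and $20t$ plain pairs. Apply Corollary 7.4 to the mixed pairs with $q=3t$, and then to the plain pairs with $q=t$. We obtain marked sets $B$ and $B'$, disjoint from each other and from the family. Let $A_0$ be the union of $B$, $B'$ and the family. It has size $O(n^{1-\theta})$.

Given $W$, repeat the following $t$ times. Take four vertices of $W$, and choose a proper reduction of them whose objects have not been used. This is possible because fewer than $10t$ objects have been used. Tile as above, and replace the four vertices in $W$ by the three that remain uncovered.

At the end $|W|=3$, and we have used exactly $3t$ mixed pairs and $t$ plain pairs. The unused pairs are tiled together with $B$ and $B'$. Each unused edge of the family is tileable by itself. ∎

### 9.2 Completing the absorber

Let $A_0$ be given by Lemma 9.1, and let $G_1=G\setminus A_0$. From now on, neighbourhoods are taken in $G_1$. For $v\in V(G_1)$, let $J_v$ be the adjacency matrix of the matching $\{uu':uu'v\in E(G_1)\}$. For $v\in A_0$, put $J_v=0$. Set
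$$m=\rho n,\qquad\rho'=(2-\gamma)\rho,\qquad\nu=2/3+\gamma.$$

Independently put each vertex of $G_1$ in $R$ with probability $\rho'$, in $Q$ with probability $n^{-\alpha/4}$, and otherwise in neither. By Chernoff's inequality and Theorem 2.4, we can fix $R$ and $Q$ such that the following hold.

- **(P1)** $|R|=\rho'n+o(n)$ and $|Q|\le t$. Every $v\in V(G_1)$ has $|R\cap N(v)|\ge\nu\rho'n$, and lies in at least $n^{1-\alpha/2}/4$ edges whose other two vertices are in $Q$.
- **(P2)** $\big\|\sum_{v\in R}J_v-\rho'\sum_vJ_v\big\|\le n^{0.6}$.

Since $\Delta_1(T_1)\le n^c$, we can greedily find a separated set consisting of $r$ and $n^{1-6c}$ parents of leaf edges. Choose one of these parents for each slot of $A_0$, and let $Z$ consist of the chosen parents and $r$. Let $\mathcal F_0$ contain one leaf edge at each chosen parent. Let $\mathcal F$ be a set of $m$ leaf edges disjoint from $Z$. Obtain $T'$ from $T_1$ by deleting the edges of $\mathcal F_0\cup\mathcal F$ and their vertices of degree one.

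Map the chosen parents to the slots of $A_0$, and map $r$ to any $v_0\notin A_0\cup R\cup Q$. Extend this map by Lemma 4.2, with $\eta=\gamma/2$, to an embedding $\phi$ of $T'$ that otherwise avoids $A_0\cup R\cup Q$. We give each vertex a weight equal to the number of edges of $\mathcal F$ of which it is the parent.

For $f\in\mathcal F$, let $p(f)$ be the image of its parent. Let $w(v)$ be the number of $f$ with $p(f)=v$. Apply Lemma 4.2(2) to the matrices $J_u$ and to the diagonal matrices $\operatorname{diag}(1_{u\notin N(v)})_v$. We can then fix $\phi$ and $\bar w$ such that the following hold.

- **(P3)** $0\le\bar w\le(1+\gamma)\rho$ and $\big\|\sum_v(w(v)-\bar w(v))J_v\big\|\le n^{0.6}$.
- **(P4)** $w(N(v))\ge m-(1+\gamma)\rho(1/3-2\gamma)n-o(n)\ge\nu m$ for all $v\in V(G_1)$.

Put $A=\phi(V(T'))\cup A_0\cup R\cup Q$ and
$$m_0=2m+t+3-|R|-|Q|.$$
Then $m_0\ge2m-|R|\ge\varepsilon n$. Let $U$ be any set of $m_0$ vertices outside $A$.

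**Claim 9.4.** *The embedding $\phi$ extends to the edges of $\mathcal F$, using vertices of $R\cup U\cup Q$.*

*Proof.* Let $W=R\cup U$, so $|W|\ge2m$. Let $H$ be the bipartite $3$-graph on $\mathcal F\cup W$ whose edges are the triples $fuu'$ with $p(f)uu'\in E(G)$. We first find a weighting of $H$ with edge weights at most $n^{-1/2}$, vertex loads at most $1$, and total weight at least $m-O(n^{0.8})$.

By linear programming duality, the largest such total weight is the minimum of
$$y(\mathcal F\cup W)+n^{-1/2}s(E(H))$$
over non-negative functions $y$ and $s$ with $y(e)+s(e)\ge1$ for every edge $e$. Take an optimal pair with $y\le1$. The optimum is at most $m$, so $s(E(H))\le n^{3/2}$.

By (P2) and (P3), for any $g:V(G_1)\to[0,n^c]$, all but $n^{0.7}$ vertices $v$ satisfy
$$\sum_{u\in N(v):\,u\circ v\in R}g(u)=\rho'g(N(v))\pm n^{0.8},\tag{9.1}$$
$$\sum_{u\in N(v)}w(u\circ v)g(u)=\sum_{u\in N(v)}\bar w(u\circ v)g(u)\pm n^{0.8}.\tag{9.2}$$
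We apply this to the four functions $1_R$, $y1_R$, $w$ and $u\mapsto\sum_{p(f)=u}y(f)$.

Call $v\in W$ *exceptional* if one of these estimates fails at $v$, and call $f\in\mathcal F$ exceptional if one fails at $p(f)$. Also call a vertex of $H$ exceptional if its edges have total $s$-value more than $n^{0.8}$. There are $O(n^{0.8})$ exceptional vertices.

Let $y_1$ and $y_2$ be the minima of $y$ over the non-exceptional vertices of $\mathcal F$ and $W$, attained at $f_0$ and $u_0$. Put $\tau=1-y_1-2y_2$. Let $y^+=\max(y-y_1,0)$ on $\mathcal F$ and $y^+=\max(y-y_2,0)$ on $W$. Then
$$y(\mathcal F\cup W)\ge(1-\tau)m+y^+(\mathcal F)+y^+(R)-O(n^{0.8}).\tag{9.3}$$
So we may assume that $\tau>0$.

An edge $e=f_0uu'$ with $u,u'\in R$ satisfies $\tau\le(y(u)-y_2)+(y(u')-y_2)+s(e)$. Sum over these edges. By (9.1) at $p(f_0)$ and (P1),
$$\tau\nu\rho'n\le2y^+(R)+O(n^{0.8}).\tag{9.4}$$

An edge $e=fu_0u$ with $u\in R$ satisfies $\tau\le(y(f)-y_1)+(y(u)-y_2)+s(e)$. By (9.1) and (P4), there are at least $\rho'\nu m-n^{0.8}$ such edges. Sum over them, estimating the first terms by (9.1) and the second by (9.2). This gives
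$$\tau\nu\rho'm\le\rho'y^+(\mathcal F)+(1+\gamma)\rho\,y^+(R)+O(n^{0.8}).\tag{9.5}$$

Multiply (9.4) by $(\rho'-(1+\gamma)\rho)/2$, add (9.5), and divide by $\rho'$. We obtain
$$y^+(\mathcal F)+y^+(R)+O(n^{0.8})\ge\tau\nu(3/2-\gamma)m\ge\tau m.$$
Together with (9.3), this shows that the required weighting exists.

Now add to $H$ the triples $fuu'$ with $u,u'\in Q$ and $p(f)uu'\in E(G)$. Raise the load of each $f$ to $1+n^{-\alpha}$ by spreading weight evenly over its new edges. The total added weight is at most $2n^{1-\alpha}$. By (P1), every vertex of $Q$ has load at most $8n^{-\alpha/2}$. A pair lies in at most $n^c$ edges, each of weight at most $n^{-1/2}$. Corollary 2.7 now gives a matching covering $\mathcal F$. ∎

After Claim 9.4, exactly $|R|+m_0+|Q|-2m=t+3$ vertices of $R\cup U\cup Q$ are unused. Apply Lemma 9.1 to them. The resulting tiling has one edge at each slot of $A_0$, and these edges embed $\mathcal F_0$. We have embedded $T_1$ into $A\cup U$ with exactly three vertices left over, so $|A|+m_0=n_1+3$. This completes the proof of Lemma 5.1, and hence of Theorem 1.3. ∎

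## 10 Concluding remarks

The example showing that $n-3$ is best possible is not a Steiner triple system. For these systems, a gap of two vertices remains.

**Question 10.1.** Does every large Steiner triple system on $n$ vertices contain every bounded degree loose tree on $n-2$ vertices?

Some bound on $\Delta_1(T)$ is needed in Theorem 1.3, as stars show. Theorem 1.2 needs no such bound, and our result does not settle the question of [8] for trees of unrestricted degree. In particular, Lemma 9.1 uses many distinct parents of leaf edges.

**Problem 10.2.** Is there a constant $C$ such that every Steiner triple system on $n$ vertices contains every loose tree on at most $n-C$ vertices?

Finally, ladders and merges rely on a pair of vertices determining exactly one further vertex, so they are specific to $k=3$.

**Problem 10.3.** For $k\ge4$, how far can the error term $\varepsilon n$ in Theorem 1.4 be reduced?
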